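\documentclass[10pt,reqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\TW}{\mathrm{TW}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}

\title{A Strong Invariance Principle for Corner Processes\\ and Longest Increasing Subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

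\begin{abstract}
We prove an almost sure invariance principle at the spectral edge. For every $\beta>0$, the Gaussian $\beta$ corner process can be coupled with a single stationary Airy$_\beta$ line ensemble $\cA$ so that, for all large $n$ at once, the rescaled top particles of level $n$ lie within $n^{-\omega}$ of the top lines at time $3n^{1/3}$. The same holds for the minors of real and complex Wigner matrices, and for the Robinson--Schensted shapes of an iid sequence. In particular, the longest increasing subsequence among the first $n$ terms has length $2\sqrt n+n^{1/6}\cA_1(6n^{1/6})+O(n^{1/6-\omega})$ almost surely. The known laws of fractional logarithm for these models thereby become one statement about one stationary process. The proof traps each model between two barriers built from a small Dyson Brownian motion. It uses the monotonicity of the discrete dynamics and needs no level repulsion estimate for the model itself.
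\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.} 60B20, 60F15, 60F17, 60C05.

\smallskip
\noindent\textbf{Keywords.} Strong invariance principle, Airy$_\beta$ line ensemble, corner process, secular dynamics, longest increasing subsequence.

\section{Introduction and main results}
\subsection{Motivation}

The largest eigenvalue of an $n\times n$ Wigner matrix has Tracy--Widom fluctuations, and so does the length of the longest increasing subsequence of $n$ independent random numbers \cite{EYY,BDJ}. Both come with a natural coupling over $n$. One takes the corners of a single infinite matrix, or the initial segments of a single infinite sequence. Kalai \cite{Kalai} asked what replaces the law of the iterated logarithm in these two settings.

The answer is the \emph{law of fractional logarithm} (LFL). For GUE corners, Paquette and Zeitouni \cite{PZ} found the upper limit. Baslingker, Basu, Bhattacharjee and Krishnapur \cite{BBBK} found the lower limit, and also treated increasing subsequences. Bao, Cipolloni, Erd\H os, Henheik and Kolupaiev \cite{BCEHK} covered general Wigner matrices. Bao and Xu \cite{BX} then reached every $\beta>0$ by working directly with the secular equations of the Gaussian $\beta$ corner process. Their theorem states that the rescaled top particle $X_1^{(n)}$ satisfies, almost surely,
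\begin{equation}\label{eq:LFL}
\limsup_{n\to\infty}\frac{X_1^{(n)}}{(\log n)^{2/3}}=(2\beta)^{-2/3},\qquad
\liminf_{n\to\infty}\frac{X_1^{(n)}}{(\log n)^{1/3}}=-(8/\beta)^{1/3}.
\end{equation}

For sums of independent variables, the law of the iterated logarithm follows from a more basic fact. By the strong invariance principle of Strassen \cite{Strassen}, sharpened by Koml\'os, Major and Tusn\'ady \cite{KMT}, the entire sequence of partial sums stays close to one Brownian path. Almost sure questions about the sums then become questions about Brownian motion. The purpose of this paper is to prove the corresponding theorem at the spectral edge.

The role of Brownian motion is played by the Airy$_\beta$ line ensemble \cite{Landon,GXZ,HZ}. Convergence to it \emph{in law, on compact time intervals}, is known for Wigner minors \cite{Sodin}, for $\beta$ corners \cite{GXZ,HXX} and for Plancherel growth \cite{BO}. Quantitative couplings are known for a single Gaussian $\beta$ ensemble \cite{LP}, and for stationary Dyson Brownian motions of different sizes when $\beta\ge1$ \cite{Landon}. These results do not control a corner process along its whole trajectory. The first $n$ levels contain about $n^{1/3}$ nearly independent windows, and the coupling has to succeed on all of them, including the exceptional ones that produce \eqref{eq:LFL}. To our knowledge, an almost sure approximation was not known even for the GUE.

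\subsection{Main results}

We consider three models.

\smallskip\noindent\textbf{(G) The Gaussian $\beta$ corner process, $\beta>0$.} Start from $x_1^{(1)}\sim\mathcal N(0,2/\beta)$. Given the row $x_1^{(n)}\ge\dots\ge x_n^{(n)}$, the next row consists of the zeros of
\begin{equation}\label{eq:secular}
\varphi_n(z)=z-g^{(n)}-\sum_{i=1}^n\frac{\xi_i^{(n)}}{z-x_i^{(n)}} .
\end{equation}
Here $g^{(n)}\sim\mathcal N(0,2/\beta)$, each $\xi_i^{(n)}$ is Gamma with shape $\beta/2$ and mean one, and all of these variables are independent \cite{NV,BX}. Row $n$ has density proportional to $e^{-\beta\sum x_i^2/4}\prod_{i<j}|x_i-x_j|^\beta$.

\smallskip\noindent\textbf{(W) Wigner minors, $\beta=1,2$.} Let $(h_{ij})_{i,j\ge1}$ be real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). The entries are centered and independent up to symmetry, and $\sup_{i,j}\E|h_{ij}|^p<\infty$ for every $p$. For $i<j$ we assume $\E|h_{ij}|^2=1$, and also $\E h_{ij}^2=0$ if $\beta=2$. Let $x_1^{(n)}\ge\dots\ge x_n^{(n)}$ be the eigenvalues of $H_n=(h_{ij})_{i,j\le n}$.

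\smallskip\noindent\textbf{(P) Plancherel growth, $\beta=2$.} Let $\lambda^{(n)}$ be the Robinson--Schensted shape of the first $n$ terms of an iid sequence with a continuous law. Its first row $\lambda_1^{(n)}$ is the length of the longest increasing subsequence of these terms \cite{Romik}.

\smallskip
The rescaled particles and the time attached to level $n$ are
\begin{equation}\label{eq:scaling}
\begin{aligned}
X_i^{(n)}&=n^{1/6}\bigl(x_i^{(n)}-2\sqrt n\bigr),& t_n&=3n^{1/3}&&\text{in (G) and (W)},\\
X_i^{(n)}&=n^{-1/6}\bigl(\lambda_i^{(n)}-2\sqrt n\bigr),& t_n&=6n^{1/6}&&\text{in (P)}.
\end{aligned}
\end{equation}

To describe the limit, let $B_1,B_2,\dots$ be independent two-sided Brownian motions. Let $Y^m=(Y^m_1\ge\dots\ge Y^m_m)$ be the stationary solution of
\begin{equation}\label{eq:DBM}
\dd Y_i=\sqrt{2/\beta}\,\dd B_i+\Bigl(\sum_{j\ne i}\frac1{Y_i-Y_j}-m^{1/3}-\frac{Y_i}{2m^{1/3}}\Bigr)\dd t .
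\end{equation}
This is Dyson Brownian motion in edge coordinates: at each time, $Y^m(t)$ has the law of $X^{(m)}$ in model (G). The \emph{Airy$_\beta$ line ensemble} $\cA=(\cA_1\ge\cA_2\ge\cdots)$ is the limit in law of $Y^m$ as $m\to\infty$. Our normalization is that of \cite{GXZ}, whose Dyson Brownian motion differs from \eqref{eq:DBM} by a deterministic change of variables. The ensemble is stationary, and $\cA_1(t)$ has the law $\TW_\beta$ of \cite{RRV}.

\begin{thm}[Strong invariance principle]\label{thm:main}
For every $\beta>0$ there is $\omega>0$ with the following property. Each of the models \textup{(G)}, \textup{(W)}, \textup{(P)} can be defined on a common probability space with an Airy$_\beta$ line ensemble $\cA$ so that, for all $D>0$ and $n\ge1$,
\begin{equation}\label{eq:main}
\P\Bigl(\max_{i\le n^\omega}\bigl|X_i^{(n)}-\cA_i(t_n)\bigr|>n^{-\omega}\Bigr)\le C_Dn^{-D}.
\end{equation}
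In particular, almost surely, $\max_{i\le n^\omega}|X_i^{(n)}-\cA_i(t_n)|\le n^{-\omega}$ for all large $n$.
\end{thm}

The exponent we obtain is small, and we do not determine the optimal one. Since every model is coupled to the same object, the models can be coupled to each other.

\begin{cor}[Universality of the whole trajectory]\label{cor:univ}
There is $\omega>0$ such that the following hold.
\begin{enumerate}
\item Any two Wigner arrays with the same $\beta$ can be coupled so that their rescaled largest eigenvalues differ by $O(n^{-\omega})$ almost surely.
\item An iid sequence and an infinite GUE matrix can be coupled so that, with $k=\lfloor8\sqrt n\rfloor$, almost surely
\[
\frac{\lambda_1^{(n)}-2\sqrt n}{n^{1/6}}=k^{1/6}\bigl(x_1^{(k)}-2\sqrt k\bigr)+O(n^{-\omega}).
\]
\end{enumerate}
\end{cor}

The theorem also transfers information between the models and their limit.

\begin{cor}\label{cor:laws}
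Let $\beta>0$.
\begin{enumerate}
\item Almost surely,
\[
\limsup_{t\to\infty}\frac{\cA_1(t)}{(\log t)^{2/3}}=\Bigl(\frac3{2\beta}\Bigr)^{2/3},\qquad
\liminf_{t\to\infty}\frac{\cA_1(t)}{(\log t)^{1/3}}=-\Bigl(\frac{24}\beta\Bigr)^{1/3}.
\]
\item In each model, $N^{-1}\sum_{n\le N}\delta_{X_1^{(n)}}$ converges weakly to $\TW_\beta$ almost surely.
\item There is $\omega>0$ such that, in each model and for every $A>0$,
\[
\frac{\P(X_1^{(n)}\ge x)}{\P(\TW_\beta\ge x)}=1+O(n^{-\omega}),\qquad
\frac{\P(X_1^{(n)}\le-y)}{\P(\TW_\beta\le-y)}=1+O(n^{-\omega}),
\]
uniformly for $0\le x\le A(\log n)^{2/3}$ and $0\le y\le A(\log n)^{1/3}$.
\end{enumerate}
\end{cor}

For $\beta=2$, part (i) is due to Basu and Bhattacharjee \cite{BB}. We deduce it from \eqref{eq:LFL}, which is not used elsewhere. Applying Theorem~\ref{thm:main} to part (i) gives back the LFL for Wigner minors and for increasing subsequences. Part (iii) determines, up to a factor tending to one, the small deviation probabilities on which the proofs of the LFL rest.

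\subsection{Proof ideas}

\paragraph{A common noise.} The increment of the $i$-th particle is driven, to leading order, by its own sequence of independent innovations. We approximate their partial sums by a Brownian motion $B_i$, and we run every $Y^m$ with these same Brownian motions. Near time $T$ the model is compared with $Y^m$, where $m$ is a \emph{small} power of $T$. Losses that are polynomial in $m$ are then harmless. Since all processes use the same noise, no gluing of time windows is needed.

\paragraph{Barriers.} A discrete step looks like a step of \eqref{eq:DBM} only when the particles are well separated. For the models themselves we have no control of small gaps at the required level of probability. We avoid the issue by monotonicity. The dynamics preserves the coordinatewise order, so it is enough to expand it at an upper and a lower barrier, which we are free to choose. We take $Y^m$, shift it up or down, and widen each gap by a small amount $r$. Testing a monotone scheme only on regular barriers is a familiar idea in numerical analysis \cite{BS}. Here it reduces the small gap problem to a single estimate for the reversible process $Y^m$, valid also for $\beta<1$, when particles collide.

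\paragraph{Contraction.} By rigidity, the model and $Y^m$ are automatically close at indices away from the edge. The barriers can be taken tighter there, and the interaction with these particles pulls the top of the barrier toward $Y^m$. This is the mechanism behind the independent restart estimate of Bao and Xu \cite{BX}, and behind Landon's construction \cite{Landon}. Those works compare two copies of one type of dynamics. The barriers let us compare a discrete dynamics with a continuous one.

\subsection{Notation}

We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. Constants may depend on $\beta$ and on the moment bounds in (W). An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $C_DT^{-D}$ for every $D$. Here $T$ is the current large parameter, and the other large parameters are powers of it. We write $a\prec b$ if $|a|\le T^\delta b$ w.o.p.\ for every $\delta>0$. Union bounds over polynomially many indices are used without comment.

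For $1\le i\le M$, let $\hat\imath=\min(i,M+1-i)$. Define the semicircle quantiles in edge coordinates, and their limits, by
\[
\int_{2+M^{-2/3}q_i^M}^2\frac{\sqrt{4-x^2}}{2\pi}\,\dd x=\frac{i-1/2}M,\qquad
a_i=-\Bigl(\frac{3\pi}2\bigl(i-\tfrac12\bigr)\Bigr)^{2/3}.
\]
Then $-q_i^M\asymp i^{2/3}$ and $q_i^M=a_i+O(i^{4/3}M^{-2/3})$. We use the rigidity estimate
\begin{equation}\label{eq:rigidity}
|X_i^{(n)}-q_i^n|\prec\hat\imath^{-1/3},\qquad 1\le i\le n .
\end{equation}
It holds in (G) by \cite[Theorem~2.4]{BEY}, and in (W) by \cite{EYY} (see \cite{BK} for our moment assumptions).

\section{Proofs of the main results}\label{sec:main}

The proof rests on three propositions. The first concerns the reference process, the second concerns the models, and the third combines them.

For every $\beta>0$, equation \eqref{eq:DBM} has a unique strong solution in the closed Weyl chamber, with no boundary term \cite{CL}. The drift is the gradient of a uniformly concave function. Two solutions with the same noise therefore approach each other exponentially fast. Letting the starting time tend to $-\infty$, we realize the stationary solution $Y^m$ as a function of the increments of $B$ that commutes with time shifts. We always use this version, so the family $(Y^m)_{m\ge1}$ is jointly stationary. Put
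\[
\gamma=\tfrac12\min(\beta,1),\qquad s(t)=\min_{i<m}\bigl(Y_i^m(t)-Y_{i+1}^m(t)\bigr).
\]

\begin{pro}[Regularity estimate]\label{prop:regular}
There is $C_0=C_0(\beta)\ge1$ such that, for each $\delta>0$ and each interval $I$ of length $2$, the following hold w.o.p.\ in $m$, for all $i\le m$ and $t,t'\in I$:
\begin{enumerate}
\item $\int_Is(t)^{-1-\gamma}\,\dd t\le m^{C_0}$;
\item $|Y_i^m(t)-Y_i^m(t')|\le m^{C_0}|t-t'|^{\gamma/2}$;
\item $|Y_i^m(t)-q_i^m|\le m^\delta\,\hat\imath^{-1/3}$.
\end{enumerate}
\end{pro}

We now index the models by time. In (G) and (W), let $\TT=\{t_n\}$ and $X_i(t_n)=X_i^{(n)}$. In (P), let the terms of the sequence arrive at the jumps of a rate one Poisson process, and let $\lambda(u)$ be the shape at time $u$. In this case set $\TT=(0,\infty)$ and
\[
X_i(6u^{1/6})=u^{-1/6}\bigl(\lambda_i(u)-i-2\sqrt u\bigr).
\]
For a large $T\in\TT$ we use the parameters
\begin{equation}\label{eq:parameters}
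\tau=T^{-1/10},\qquad r=\tau^{\gamma/5},\qquad K=\lfloor T^\kappa\rfloor,\qquad L=K^{15}.
\end{equation}
The constant $\kappa=\kappa(\beta)>0$ is fixed so small that
\begin{equation}\label{eq:kappa}
L\le T^{1/200},\qquad K^{46C_0+50}\le r^{-\gamma}.
\end{equation}
Note that $r\ge\tau^{1/10}=T^{-1/100}$ and $rL\le K^{-1}$. We will follow the top $K$ particles over blocks of length about $\tau$. The particles below index $L$ act on them as a constant force. Accordingly, for $j\le K$ define
\[
b_j(V)=\sum_{i\le L,\ i\ne j}\frac1{V_j-V_i}-c_L,\qquad c_L=\frac2\pi\Bigl(\frac{3\pi L}2\Bigr)^{1/3}.
\]
Call $V\in\R^L$ \emph{separated} if, for every $j\le K$, we have $|V_j|\le K/2$, $V_i\ge V_j+r$ for $i<j$, and $V_i\le V_j-r$ for $j<i\le L$.

\begin{pro}[Block estimate]\label{prop:block}
Each model can be coupled with independent two-sided Brownian motions $(B_i)_{i\ge1}$, not depending on $T$, so that the following two statements hold w.o.p.
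\begin{enumerate}
\item For all $t\in\TT\cap[T/2,T]$ and $i\le L$, we have $|X_i(t)-a_i|\le K^{1/10}i^{-1/3}$.
\item Let $t',t''\in\TT\cap[T/2,T]$ satisfy $\tau\le t''-t'\le2\tau$. Let $\sigma\in\{1,-1\}$, and let $V$ be any separated vector such that
\begin{equation}\label{eq:blockhyp}
\begin{aligned}
&\sigma(X_j(t')-V_j)\le0&&\text{for }j\le K,\\
&\sigma(X_i(t)-V_i)\le0&&\text{for }K<i\le L,\ t\in\TT\cap[t',t''].
\end{aligned}
\end{equation}
Then, for all $j\le K$,
\begin{equation}\label{eq:block}
\sigma\Bigl(X_j(t'')-V_j-\sqrt{2/\beta}\,\bigl(B_j(t'')-B_j(t')\bigr)-(t''-t')\,b_j(V)\Bigr)\le C\tau K^{-3/2}.
\end{equation}
\end{enumerate}
\end{pro}

In (ii), one event works for all choices of $t',t'',\sigma,V$. We may thus let $V$ depend on $B$, even though the coupling is not adapted.

\begin{pro}[Comparison estimate]\label{prop:compare}
Under the coupling of Proposition~\ref{prop:block}, for every $m$ with $K^{45}\le m\le K^{46}$, w.o.p.
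\[
\max_{j\le K}|X_j(T)-Y_j^m(T)|\le3K^{-1/5}.
\]
\end{pro}

Propositions~\ref{prop:regular} and~\ref{prop:compare} are proved in Section~\ref{sec:compare}. Proposition~\ref{prop:block} is proved in Sections~\ref{sec:secular} and~\ref{sec:plancherel}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{Step 1: Construction of $\cA$.} Let $m$ be large and $m\le m'\le2m$. In model (G), choose $T\in\TT$ with $K^{45}\le m$ and $2m\le K^{46}$. Two applications of Proposition~\ref{prop:compare} give, w.o.p.,
\[
\max_{j\le K}|Y_j^m(T)-Y_j^{m'}(T)|\le6K^{-1/5}.
\]
This statement involves only $B$. By joint stationarity it holds with any fixed time in place of $T$. We apply it on a fine polynomial grid and use Proposition~\ref{prop:regular}(ii). For each interval $I$ of length $2$, we obtain w.o.p.
\[
\sup_{t\in I}\max_{j\le m^{1/46}}|Y_j^m(t)-Y_j^{m'}(t)|\le7m^{-1/230}.
\]
Sum these bounds along $m,2m,4m,\dots$. By the Borel--Cantelli lemma, each $Y_j^m$ converges almost surely and locally uniformly to a continuous process $\cA_j$, and w.o.p.
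\begin{equation}\label{eq:YA}
\sup_{t\in I}\max_{j\le m^{1/46}}|Y_j^m(t)-\cA_j(t)|\lesssim m^{-1/230}.
\end{equation}
Thus $\cA$ is an Airy$_\beta$ line ensemble. It is a function of the increments of $B$ that commutes with time shifts.

Take $m=K^{45}$ in \eqref{eq:YA} and in Proposition~\ref{prop:regular}(ii). By \eqref{eq:kappa}, there is $\omega_0>0$ such that w.o.p.
\begin{equation}\label{eq:modulus}
\max_{j\le T^{\omega_0}}\ \sup_{|t-T|\le T^{-1/10}}|\cA_j(t)-\cA_j(T)|\le T^{-\omega_0}.
\end{equation}

\textit{Step 2: The three models.} Fix a model, and build $\cA$ from the Brownian motions of Proposition~\ref{prop:block}. Proposition~\ref{prop:compare} and \eqref{eq:YA}, with $m=K^{45}$, show after decreasing $\omega_0$ that w.o.p.
\begin{equation}\label{eq:XA}
\max_{j\le T^{\omega_0}}|X_j(T)-\cA_j(T)|\le T^{-\omega_0}.
\end{equation}
This proves the theorem for (G) and (W).

For (P), put $u_\pm=n\pm n^{3/5}$. The $n$-th term arrives between $u_-$ and $u_+$ w.o.p., and then $\lambda_j(u_-)\le\lambda_j^{(n)}\le\lambda_j(u_+)$ for all $j$. We have
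\[
n^{-1/6}|\sqrt{u_\pm}-\sqrt n|\lesssim n^{-1/15},\qquad |u_\pm/n-1|=n^{-2/5},\qquad |6u_\pm^{1/6}-t_n|\lesssim n^{-7/30}.
\]
Hence \eqref{eq:main} follows from \eqref{eq:XA} at the two times $6u_\pm^{1/6}$, from \eqref{eq:modulus}, and from Proposition~\ref{prop:block}(i). The almost sure statement follows from the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:univ}]
Take the two models conditionally independent given a common $\cA$. Part (i) is then immediate. For (ii), note that $|3k^{1/3}-6n^{1/6}|\lesssim n^{-1/3}$, and use \eqref{eq:modulus}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:laws}]
By \eqref{eq:modulus} and the Borel--Cantelli lemma, the oscillation of $\cA_1$ on $[t_n,t_{n+1}]$ tends to zero almost surely. In model (G) we have $\log n\sim3\log t_n$. Thus (i) follows from \eqref{eq:LFL} and Theorem~\ref{thm:main}.

For (ii), write $n=(t_n/a)^a$, with $a=3$ or $a=6$. For bounded Lipschitz $f$, almost surely,
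\[
\sum_{n\le N}f(X_1^{(n)})=\int_0^{t_N}f(\cA_1(t))\,\dd(t/a)^a+o(N).
\]
The process $\cA$ is ergodic, being a factor of Brownian increments. Birkhoff's theorem and an integration by parts show that the integral is $N\E f(\TW_\beta)+o(N)$. It remains to let $f$ range over a countable convergence determining class.

For (iii), let $F(x)=\P(\TW_\beta\ge x)$. The law of $Y_1^m(0)$ is a marginal of a log-concave law, so $\log F$ is concave. By \cite{RRV}, $|\log F(x)|\lesssim1+x^{3/2}$ for $x\ge0$. In the stated range we therefore have $F(x)\ge n^{-C}$, and concavity gives
\[
|\log F(x\pm n^{-\omega})-\log F(x)|\le n^{-\omega}|\log F(x+2)|\lesssim n^{-\omega}\log n .
\]
Combining this with \eqref{eq:main} for a large $D$ proves the first estimate, with $\omega/2$ in place of $\omega$. The second is proved in the same way, using $|\log\P(\TW_\beta\le-y)|\lesssim1+y^3$ from \cite{RRV}.
\end{proof}

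\section{Proofs of the regularity and comparison estimates}\label{sec:compare}

We begin with the time spent near collisions. Expectation bounds would not suffice here, so we prove an exponential moment bound.

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Let $\pi_m$ be the stationary law. It is log-concave, and $Y^m$ is the reversible diffusion associated with the closure of
\[
\mathcal E(f)=\beta^{-1}\int|\nabla f|^2\,\dd\pi_m,\qquad f\in C_c^\infty(\R^m);
\]
see \cite{CL,ASZ}. Fix $k<m$. Put $s_k=Y_k-Y_{k+1}$, and let $\partial=\partial_1+\dots+\partial_k$ be the derivative in the direction that opens this gap. Then $\partial s_k=1$, and
\[
\partial\log\pi_m=\beta\sum_{i\le k<j}\frac1{Y_i-Y_j}-\beta U\ge\frac\beta{s_k}-\beta U,
\qquad U=\sum_{i\le k}\Bigl(m^{1/3}+\frac{Y_i}{2m^{1/3}}\Bigr).
\]
Since $\gamma<\beta$, the function $s_k^{-\gamma}f^2\pi_m$ vanishes at $s_k=0$. The integral of its $\partial$-derivative is thus zero. Using $\gamma\le\beta/2$ and $|\partial f|\le\sqrt m\,|\nabla f|$, we get
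\[
\int\Bigl(\frac\beta2s_k^{-1-\gamma}-\beta|U|s_k^{-\gamma}\Bigr)f^2\,\dd\pi_m
\le2\int s_k^{-\gamma}|f\,\partial f|\,\dd\pi_m
\le\mathcal E(f)+\beta m\int s_k^{-2\gamma}f^2\,\dd\pi_m .
\]
As $\gamma\le1/2$, Young's inequality gives
\[
\int Wf^2\,\dd\pi_m\le\mathcal E(f),\qquad W=\frac\beta4s_k^{-1-\gamma}-C(U^2+m^3).
\]
Hence, for every constant $N$, the Feynman--Kac semigroup with potential $\min(W,N)$ is a contraction on $L^2(\pi_m)$. This use of the variational formula is standard in hydrodynamic limits \cite[Appendix~1]{KL}. Letting $N\to\infty$ gives $\E\exp\int_IW(Y^m(t))\,\dd t\le1$. In particular, $\int_IW\,\dd t\le m$ w.o.p.

Under $\pi_m$, the $p$-th moment of $|Y|$ is at most $C_pm^{2p}$. By stationarity and Jensen's inequality, $\int_I(U^2+|Y|^2)\,\dd t\le m^C$ w.o.p. Summing over $k$ proves (i).

The drift in \eqref{eq:DBM} is bounded by $m/s(t)+m+|Y|$. By (i) and H\"older's inequality, its integral over $[t,t']\subset I$ is at most $m^C|t-t'|^{\gamma/(1+\gamma)}$. Together with the H\"older continuity of the $B_i$, this proves (ii) after enlarging $C_0$. Finally, (iii) follows from \eqref{eq:rigidity} on a fine polynomial grid and from (ii).
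\end{proof}

The next lemma computes the force exerted by the distant particles.

\begin{lem}\label{lem:far}
Let $M\ge L^3$, $|w|\le K$, and $|Z_i-q_i^M|\le K$ for all $i\le M$. Then
\[
\sum_{i>L}\Bigl|\frac1{w-Z_i}-\frac1{|q_i^M|}\Bigr|\lesssim K^{-4},\qquad
\sum_{i>L}\frac1{|q_i^M|}=M^{1/3}-c_L+O(K^{-4}).
\]
\end{lem}

\begin{proof}
The $i$-th term of the first sum is $O(Ki^{-4/3})$, and $KL^{-1/3}=K^{-4}$. Let $\rho$ be the semicircle density, and define $x_*$ by $\int_{x_*}^2\rho=L/M$. By monotonicity, the second sum equals
\[
M^{1/3}\int_{-2}^{x_*}\frac{\rho(x)}{2-x}\,\dd x+O(L^{-2/3}).
\]
The integral over $[-2,2]$ equals one. Since $\rho(x)=\pi^{-1}\sqrt{2-x}\,(1+O(2-x))$, the integral over $[x_*,2]$ is $M^{-1/3}c_L(1+O((L/M)^{2/3}))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Write $Y=Y^m$. Choose times $T_0<\dots<T_P=T$ in $\TT$ with
\[
\tau_p:=T_{p+1}-T_p\in[\tau,2\tau],\qquad T-T_0=K^{6/5}-2K^{4/5}+O(1).
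\]
We work on the event where Proposition~\ref{prop:block} holds and Proposition~\ref{prop:regular} holds throughout $[T_0,T]$, with a small $\delta$. The rest of the argument is deterministic.

Since $m\ge L^3$, we have
\begin{equation}\label{eq:Yrig}
|Y_i(t)-a_i|\le K^{1/10}i^{-1/3},\qquad i\le L,\ t\in[T_0,T].
\end{equation}
By Proposition~\ref{prop:regular}(ii) and \eqref{eq:kappa}, each $Y_i$ moves by at most $r$ during a block $[T_p,T_{p+1}]$. By \eqref{eq:DBM} and Lemma~\ref{lem:far}, for $j\le K$,
\begin{equation}\label{eq:Yblock}
Y_j(T_{p+1})-Y_j(T_p)=\sqrt{2/\beta}\,\bigl(B_j(T_{p+1})-B_j(T_p)\bigr)+\int_{T_p}^{T_{p+1}}b_j(Y(t))\,\dd t+O(\tau K^{-2}).
\end{equation}

\textit{Step 1: The barriers.} Define their widths by
\[
e_0=K^{1/5},\qquad e_{p+1}=e_p-\frac{\tau_p}K+\eta_p,\qquad
\eta_p=36L^3r^\gamma\int_{T_p}^{T_{p+1}}s(t)^{-1-\gamma}\,\dd t .
\]
Proposition~\ref{prop:regular}(i) and \eqref{eq:kappa} give $\sum_p\eta_p\le36L^3r^\gamma K^2m^{C_0}\le K^{-1}$. Consequently,
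\[
K^{-1/5}\le e_p\le2K^{1/5}\quad\text{for all }p,\qquad e_P=2K^{-1/5}+O(K^{-1}).
\]
Fix $\sigma\in\{1,-1\}$ and put
\[
\widehat Y_i^p=Y_i(T_p)-ri,\qquad
V_i^p=\widehat Y_i^p+\begin{cases}\sigma e_p,&i\le2K,\\ \sigma e_p/2,&2K<i\le L.\end{cases}
\]
For $j\le K$ and $i>2K$, \eqref{eq:Yrig} gives $\widehat Y_j^p-\widehat Y_i^p\gtrsim K^{2/3}$, which is much larger than $e_p$. Among the indices up to $2K$, consecutive entries of $V^p$ differ by at least $r$. Hence $V^p$ is separated.

For $K<i\le L$ and $t\in\TT\cap[T_p,T_{p+1}]$, Proposition~\ref{prop:block}(i) and \eqref{eq:Yrig} give
\[
\sigma(X_i(t)-V_i^p)\le2K^{-7/30}+rL-e_p/2\le0 .
\]
So the second condition in \eqref{eq:blockhyp} always holds. We will prove by induction on $p$ that
\begin{equation}\label{eq:induction}
\sigma(X_j(T_p)-V_j^p)\le0,\qquad j\le K .
\end{equation}
For $p=0$ this follows from the same rigidity bounds, since $e_0=K^{1/5}$.

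\textit{Step 2: The drift of the barrier.} Fix $j\le K$. The terms with $i\le2K$ are the same in $b_j(V^p)$ and $b_j(\widehat Y^p)$. Therefore
\begin{equation}\label{eq:contraction}
\sigma\bigl(b_j(V^p)-b_j(\widehat Y^p)\bigr)
=-\frac{e_p}2\sum_{2K<i\le L}\frac1{(V_j^p-V_i^p)(\widehat Y_j^p-\widehat Y_i^p)}
\le-ce_pK^{-1/3}\le-\frac2K .
\end{equation}
Here all terms of the sum are positive, and we kept those with $i\le3K$.

Next let $t\in[T_p,T_{p+1}]$ and $i\ne j$, with $i\le L$. Put $d=|Y_j(t)-Y_i(t)|$ and $\hat d=|\widehat Y_j^p-\widehat Y_i^p|$. Then $\hat d\ge r$ and $|d-\hat d|\le3rL$. If $d\ge6rL$, then $|1/d-1/\hat d|\le6rL/d^2$. If $d<6rL$, then $|1/d-1/\hat d|\le6L/d$. In both cases
\[
|1/d-1/\hat d|\le6L(6rL)^\gamma d^{-1-\gamma}\le36L^2r^\gamma s(t)^{-1-\gamma}.
\]
Summing over $i$ and integrating in $t$, we obtain
\begin{equation}\label{eq:spread}
\int_{T_p}^{T_{p+1}}\bigl|b_j(\widehat Y^p)-b_j(Y(t))\bigr|\,\dd t\le\eta_p .
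\end{equation}

\textit{Step 3: Induction.} Assume \eqref{eq:induction} for $p$. Apply \eqref{eq:block} with $V=V^p$ and subtract \eqref{eq:Yblock}. The Brownian increments cancel, and \eqref{eq:contraction} and \eqref{eq:spread} give
\[
\sigma\bigl(X_j(T_{p+1})-Y_j(T_{p+1})+rj\bigr)\le e_p-\frac{2\tau_p}K+\eta_p+C\tau K^{-3/2}\le e_{p+1}.
\]
This is \eqref{eq:induction} for $p+1$. Taking $p=P$ and both signs, we conclude that $|X_j(T)-Y_j(T)|\le e_P+rK\le3K^{-1/5}$.
\end{proof}

\section{Proof of the block estimate for the secular dynamics}\label{sec:secular}

Models (G) and (W) are treated together. In (W), let $u_1,\dots,u_n$ be a measurable choice of orthonormal eigenvectors of $H_n$, and put
\[
h=(h_{k,n+1})_{k\le n},\qquad g^{(n)}=h_{n+1,n+1},\qquad \xi_i^{(n)}=|\langle u_i,h\rangle|^2 .
\]
In both models, $x^{(n+1)}$ is the spectrum of the matrix obtained by bordering $\operatorname{diag}(x^{(n)})$ with the entries $(\xi_i^{(n)})^{1/2}$ and the corner $g^{(n)}$. Consecutive rows thus interlace. Moreover, with $x_0^{(n)}=\infty$, the Schur complement formula for the inertia gives
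\begin{equation}\label{eq:inertia}
x_j^{(n)}<z<x_{j-1}^{(n)}\ \text{ and }\ \sigma\varphi_n(z)>0\quad\Longrightarrow\quad\sigma\bigl(x_j^{(n+1)}-z\bigr)<0 .
\end{equation}
Besides \eqref{eq:rigidity}, we need only the following properties of the innovations.

\begin{lem}\label{lem:innovations}
In \textup{(G)} and \textup{(W)} we have $g^{(n)}\prec1$, and $\sum_ic_i(\xi_i^{(n)}-1)\prec\|c\|_2$ for deterministic $c\in\R^n$. Moreover, on an extension of the probability space there are independent Gamma variables $(\chi_i^{(n)})_{i,n\ge1}$, with shape $\beta/2$ and mean one, such that
\begin{equation}\label{eq:chi}
\max_{i\le n^{1/100}}|\xi_i^{(n)}-\chi_i^{(n)}|\prec n^{-2/5}.
\end{equation}
\end{lem}

\begin{proof}
For (G), take $\chi_i^{(n)}=\xi_i^{(n)}$ for $i\le n$, and use standard moment bounds for independent sums.

In (W), $\sum_ic_i\xi_i^{(n)}$ is a quadratic form in $h$. Its matrix is independent of $h$, has trace $\sum_ic_i$, and has Hilbert--Schmidt norm $\|c\|_2$. The large deviation bound for quadratic forms \cite{BK} gives the second assertion.

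For \eqref{eq:chi} we use a theorem of Zaitsev \cite{Zaitsev}. A sum of independent centered vectors in $\R^d$, each bounded in norm by $b$, can be coupled with a centered Gaussian vector of the same covariance so that their distance exceeds $y$ with probability at most $Cd^3\exp(-y/(Cd^3b))$.

Condition on $H_n$ and on all variables constructed earlier. Regard $\zeta=(\langle u_i,h\rangle)_{i\le n^{1/100}}$ as a vector in $\R^d$, where $d\le2n^{1/100}$. It is a sum of $n$ independent centered vectors, with total covariance $\beta^{-1}I$. Truncate the entries of $h$ at $n^\delta$ and recenter them. This changes the covariance by $O(n^{-D})$, and changes $\zeta$ by $O(n^{-D})$ w.o.p., for every $D$. Delocalization \cite{EYY,BK} states that $\max_{i,k}|u_i(k)|\prec n^{-1/2}$. On the corresponding event, the summands are bounded by $b=n^{-1/2+1/200+3\delta}$. Taking $y=n^{-9/20}$ and $\delta$ small, we obtain a vector $Z$ with conditional law $\mathcal N(0,\beta^{-1}I)$ such that $|\zeta-Z|\le2n^{-9/20}$ w.o.p. Off the delocalization event, let $Z$ be an independent Gaussian vector.

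This coupling can be chosen measurably in the conditioning variables \cite{MP}. The vectors $Z$ obtained at different levels are independent, because their conditional laws are deterministic. Put $\chi_i^{(n)}=|Z_i|^2$, where $Z_i\in\R^\beta$ is the $i$-th component, and use fresh Gamma variables for the remaining $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block} for \textup{(G)} and \textup{(W)}]
Part (i) follows from \eqref{eq:rigidity}. For part (ii), write $\eps_n=n^{-1/3}$. When $t_n\in[T/2,T]$, we have $\eps_n\asymp T^{-1}$.

\textit{Step 1: The coupling and the good event.} By \cite{KMT}, there are independent Brownian motions $W_i$ such that, for $N\ge2$ and $y\ge0$,
\[
\P\Bigl(\sup_{v\le N}\Bigl|\sum_{n\le v}(\chi_i^{(n)}-1)-\sqrt{2/\beta}\,W_i(v)\Bigr|>C\log N+y\Bigr)\le Ce^{-cy}.
\]
Define $B_i(3v^{1/3})=\int_0^vu^{-1/3}\,\dd W_i(u)$. These are independent standard Brownian motions, and we extend them independently to negative times.

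Consider a range of levels $n_1\le n<n_2$ with $t_{n_1},t_{n_2}\in[T/2,T]$ and $\Delta t:=t_{n_2}-t_{n_1}\le2\tau$. Let $\Delta B_j$ be the corresponding increment of $B_j$. We claim that w.o.p., for all such ranges and all distinct $i,j\le L$,
\begin{equation}\label{eq:sums}
\begin{gathered}
\sum_n\eps_n(\xi_j^{(n)}-1)=\sqrt{2/\beta}\,\Delta B_j+O(\tau T^{-1/6}),\qquad |\Delta B_j|\le\tau^{9/20},\\
\sum_n\eps_n^2\xi_j^{(n)}=\Delta t+O(\tau T^{-1/6}),\qquad
\sum_n\eps_n^2\xi_i^{(n)}\xi_j^{(n)}=\Delta t+O(\tau T^{-1/6}).
\end{gathered}
\end{equation}
Indeed, the range contains $O(\tau T^2)$ levels. By \eqref{eq:chi}, replacing $\xi$ by $\chi$ changes each sum by an amount $\prec\tau T^{-1/5}$. After this replacement, the first identity holds with an error $\prec T^{-1}$, by integration by parts. The last two sums have independent terms, mean $\Delta t+O(T^{-2})$, and fluctuations $\prec\tau^{1/2}T^{-1}$. The bound on $\Delta B_j$ is a Gaussian tail estimate.

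By Lemma~\ref{lem:innovations}, we may also assume that all $|g^{(n)}|$ and $\xi_i^{(n)}$ are at most $K^{1/10}$. The same lemma gives $\sum_{i>L}(\xi_i^{(n)}-1)/|q_i^n|\prec L^{-1/6}=K^{-5/2}$. With \eqref{eq:rigidity} and Lemma~\ref{lem:far}, we get w.o.p.
\begin{equation}\label{eq:farxi}
\sum_{i>L}\frac{\xi_i^{(n)}}{w-X_i^{(n)}}=\eps_n^{-1}-c_L+O(K^{-2})\qquad\text{for all }|w|\le K .
\end{equation}
None of these events involves $V$, and from now on we argue deterministically.

\textit{Step 2: A barrier inside the block.} Let $t'=t_{n'}$ and $t''=t_{n''}$. For $K<i\le L$, set $v_i^{(n)}=V_i$ at all levels. For $j\le K$, set $v_j^{(n')}=V_j$ and
\begin{equation}\label{eq:barrier}
\begin{aligned}
v_j^{(n+1)}&=v_j^{(n)}+\eps_n(\xi_j^{(n)}-1)+\eps_n^2\xi_j^{(n)}\theta_j^{(n)}+\sigma K^2\eps_n^3,\\
\theta_j^{(n)}&=\sum_{i\le L,\ i\ne j}\frac{\xi_i^{(n)}}{V_j-V_i}-c_L+\sigma K^{-3/2}.
\end{aligned}
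\end{equation}
Since $V$ is separated, $|\theta_j^{(n)}|\lesssim K^{1/10}L/r\le T^{1/50}$. By \eqref{eq:sums},
\begin{gather}
|v_j^{(n)}-V_j|\le\tau^{2/5}\qquad(n'\le n\le n''),\label{eq:frozen}\\
v_j^{(n'')}=V_j+\sqrt{2/\beta}\,\bigl(B_j(t'')-B_j(t')\bigr)+(t''-t')\,b_j(V)+O(\tau K^{-3/2}).\notag
\end{gather}
It therefore suffices to prove that
\begin{equation}\label{eq:order}
\sigma(X_i^{(n)}-v_i^{(n)})\le0,\qquad i\le L,\ n'\le n\le n''.
\end{equation}
For $i>K$, and for $n=n'$, this is the hypothesis \eqref{eq:blockhyp}.

\textit{Step 3: The order is preserved.} Assume \eqref{eq:order} at level $n$, fix $j\le K$, and drop the index $n$ from the notation. Put
\[
w=v_j+\eps\xi_j(1+\eps\theta_j),\qquad z=2\sqrt n+n^{-1/6}w .
\]
Then $|w|\le K$, and
\[
(n+1)^{1/6}\bigl(z-2\sqrt{n+1}\bigr)=w-\eps+O(K\eps^3).
\]
The last term of \eqref{eq:barrier} dominates this error. So it is enough to show that $\sigma(x_j^{(n+1)}-z)\le0$. Eigenvalues depend continuously on $\xi_j$, and $\theta_j$ does not depend on it, so we may assume $\xi_j>0$.

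By \eqref{eq:frozen}, and because $\tau^{2/5}$ is much smaller than $r$, we have $v_i>w$ for $i<j$ and $v_i<w$ for $j\le i\le L$. If $\sigma=1$, then $w>v_j\ge X_j$, and the case $w\ge X_{j-1}$ follows from interlacing. If $\sigma=-1$, then $w<v_{j-1}\le X_{j-1}$, and the case $w\le X_j$ follows from interlacing. We are left with
\[
X_j<w<X_{j-1}.
\]
Now $X_i$ and $v_i$ lie on the same side of $w$ for every $i\le L$. The function $u\mapsto1/(w-u)$ increases on each side of $w$. Hence \eqref{eq:order} gives
\[
\sigma\sum_{i\le L}\frac{\xi_i}{w-X_i}\le\sigma\sum_{i\le L}\frac{\xi_i}{w-v_i}.
\]
On the right, the term $i=j$ equals $\eps^{-1}(1+\eps\theta_j)^{-1}$. In the other terms we may replace $w-v_i$ by $V_j-V_i$. By \eqref{eq:frozen}, the total cost is $O(K^{1/10}L\tau^{2/5}r^{-2})=O(K^{-2})$. Finally,
\[
n^{-1/2}\varphi_n(z)=2+\eps^2w-n^{-1/2}g-\eps\sum_{i=1}^n\frac{\xi_i}{w-X_i}.
\]
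Inserting \eqref{eq:farxi} and the definition of $\theta_j$, we obtain
\[
\sigma n^{-1/2}\varphi_n(z)\ge\sigma\Bigl(1-\frac1{1+\eps\theta_j}-\eps\theta_j\Bigr)+\eps K^{-3/2}-C\eps K^{-2}>0,
\]
because the bracket is $O(\eps^2\theta_j^2)$. By \eqref{eq:inertia}, the order \eqref{eq:order} holds at level $n+1$.
\end{proof}

\section{Proof of the block estimate for Plancherel growth}\label{sec:plancherel}

At Poisson time $u$, write
\[
R=2\sqrt u,\qquad\eps=u^{-1/6},\qquad\ell_i=\lambda_i(u)-i .
\]
Thus $X_i(t)=\eps(\ell_i-R)$ at $t=6u^{1/6}$, and again $\eps\asymp T^{-1}$ for $t\in[T/2,T]$. The shape is a Markov process, in which row $j$ gains a box at rate
\begin{equation}\label{eq:rates}
p_j=\frac{\dim(\lambda+\square_j)}{(|\lambda|+1)\dim\lambda}=\frac1{\ell_j+k+1}\prod_{i\le k,\ i\ne j}\Bigl(1+\frac1{\ell_j-\ell_i}\Bigr).
\end{equation}
Here $k\ge j$ is any integer exceeding the number of rows, and the second equality is Frobenius' dimension formula; see \cite{Romik}. Each factor is nonnegative and increases with $\ell_i$ on either side of $\ell_j$. This takes the place of the monotonicity of the secular equation.

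We first need rigidity. Let $\mu$ be the arcsine law on $[-R,R]$, and put $\Phi(x)=\int(y-x)_+\,\mu(\dd y)$. Then $-\Phi'(x)=\mu([x,\infty))$, and $\Phi(x)=-x$ for $x\le-R$. Define $\bar\ell_i$ by $\Phi(\bar\ell_i)=i-1/2$. For $i\le6R$, direct computation gives
\begin{equation}\label{eq:ellbar}
\eps(R-\bar\ell_i)\asymp i^{2/3},\qquad\eps(\bar\ell_i-R)=a_i+O(\eps^2i^{4/3}).
\end{equation}

\begin{lem}\label{lem:Prigid}
Uniformly for $6u^{1/6}\in[T/2,T]$ and $i\le6R$, we have $\eps|\ell_i-\bar\ell_i|\prec i^{-1/3}$. Moreover, w.o.p.\ the shape has at most $2R$ rows.
\end{lem}

\begin{proof}
The number of boxes added in unit time is $\prec1$, so it suffices to treat a fixed $u$. Write $J_y=J_y(R)$ for the Bessel function. By \cite{BOO,Joh}, the set $\{\ell_i\}\subset\mathbb Z$ is determinantal, with the projection kernel
\[
\mathsf K(y,y')=\sum_{a\ge1}J_{y+a}J_{y'+a}=\frac R2\,\frac{J_yJ_{y'+1}-J_{y+1}J_{y'}}{y-y'} .
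\]
Hence $\cN(x)=\#\{i:\ell_i\ge x\}$, $x\in\mathbb Z$, is distributed as a sum of independent Bernoulli variables \cite{HKPV}. We use the following classical bounds \cite[\S\S10.14, 10.20]{DLMF}, where $w_y=(|R^2-y^2|+R^{4/3})^{1/4}$:
\begin{equation}\label{eq:Bessel}
\begin{aligned}
&|J_y|\lesssim w_y^{-1},\quad|J_y'|\lesssim w_y/R&&\text{for }|y|\le2R,\\
&|J_y|\le\exp\bigl(-\tfrac13(|y|-R)^{3/2}|y|^{-1/2}\bigr)&&\text{for }|y|\ge R.
\end{aligned}
\end{equation}

\textit{The mean.} We have $\E\cN(x)=\int(y-x)_+\,\nu(\dd y)$, where $\nu=\sum_yJ_y^2\delta_y$. The probability measures $\nu$ and $\mu$ are symmetric. Their characteristic functions are $J_0(2R\sin(\alpha/2))$ and $J_0(R\alpha)$. From $|y|=\pi^{-1}\int(1-\cos y\alpha)\alpha^{-2}\,\dd\alpha$ and $|J_0(v)|+|J_0'(v)|\lesssim v^{-1/2}$, we get
\[
|\E\cN(x)-\Phi(x)|\lesssim1+\int_0^1\frac{\min(R\alpha^3,1)}{(R\alpha)^{1/2}\alpha^2}\,\dd\alpha\lesssim1 .
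\]

\textit{The variance.} We have $\operatorname{Var}\cN(x)=\sum_{y\ge x>y'}\mathsf K(y,y')^2$. By \eqref{eq:Bessel}, the terms with $\max(|y|,|y'|)>2R$ contribute $O(1)$. For the other terms, the recurrence $J_{y+1}=(y/R)J_y-J_y'$ gives
\[
|\mathsf K(y,y')|\lesssim|J_yJ_{y'}|+\frac{w_y/w_{y'}+w_{y'}/w_y}{|y-y'|}.
\]
The first summand contributes $O(1)$, since $\sum_yJ_y^2=1$. Put $d_y=1+||y|-R|$. Then $(w_{y'}/w_y)^2\lesssim1+(|y-y'|/d_y)^{1/2}$. For fixed $y$, the sum of $(w_{y'}/w_y)^2(y-y')^{-2}$ over $y'$ on the other side of $x$ is therefore $O((1+|y-x|)^{-1}+d_y^{-1})$. Summing over $y$ gives $\operatorname{Var}\cN(x)\lesssim\log R$.

Bernstein's inequality now yields $|\cN(x)-\Phi(x)|\prec1$. By the last bound in \eqref{eq:Bessel}, w.o.p.\ $\cN(x)=0$ for $x\ge R+R^{1/3+\delta}$. Since $|\Phi'(\bar\ell_i)|\asymp\eps i^{1/3}$, these two facts imply the first assertion. The second follows from the bound on the first row, because the law of $\lambda(u)$ is invariant under transposition.
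\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block} for \textup{(P)}]
Part (i) follows from Lemma~\ref{lem:Prigid} and \eqref{eq:ellbar}. We prove (ii).

\textit{Step 1: The rates.} Take $k=\lceil5R\rceil$ in \eqref{eq:rates}, and let $j\le K$. On the event of Lemma~\ref{lem:Prigid}, for $L<i\le k$,
\[
\log\Bigl(1+\frac1{\ell_j-\ell_i}\Bigr)=\frac1{R-\bar\ell_i}+O(\eps Ki^{-4/3}).
\]
Comparing the sum with an integral, as in Lemma~\ref{lem:far}, gives
\[
\sum_{L<i\le k}\frac1{R-\bar\ell_i}=\int_{-k}^R\frac{\mu([x,\infty))}{R-x}\,\dd x-\eps c_L+O(\eps K^{-4}).
\]
The integral equals $\log(R+k)-\int\log(R-y)\,\mu(\dd y)=\log(R+k)-\log(R/2)$. Also, $\log(\ell_j+k+1)=\log(R+k)+O(K\eps^2)$. Therefore
\begin{equation}\label{eq:Prates}
\sqrt u\,p_j=\exp\bigl(-\eps c_L+O(\eps K^{-2})\bigr)\prod_{i\le L,\ i\ne j}\Bigl(1+\frac1{\ell_j-\ell_i}\Bigr).
\end{equation}

\textit{Step 2: The coupling.} Let $\Pi_1,\Pi_2,\dots$ be independent Poisson point processes on $(0,\infty)^2$ with intensity $u^{-1/2}\,\dd u\,\dd y$. We realize the growth by adding a box to row $j$ at each atom $(u,y)$ of $\Pi_j$ with $y\le\sqrt u\,p_j(\lambda(u-))$. The count $\Pi_j((0,u]\times(0,1])$ is a rate one Poisson process in the variable $R$. By \cite{KMT}, it equals $R+W_j(R)$ up to an error $\prec1$, for independent Brownian motions $W_j$. Define
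\[
B_j(6u^{1/6})=\int_0^uv^{-1/6}\,\dd W_j(2\sqrt v).
\]
Since $\dd t=\eps^2\,\dd R$, these are independent standard Brownian motions. We extend them independently to negative times.

Let $u'\le u$ correspond to times $t'\le t$ in $[T/2,T]$ with $t-t'\le2\tau$, and write $\eps'=\eps(u')$. We claim that w.o.p., for all such times, all $j\le K$ and all $|\theta|\le T^{1/50}$,
\begin{equation}\label{eq:counts}
\eps'\Bigl(\Pi_j\bigl((u',u]\times(0,1+\eps'\theta]\bigr)-R(u)+R(u')\Bigr)=B_j(t)-B_j(t')+(t-t')\theta+O(\tau T^{-1/6}).
\end{equation}
For $\theta=0$, this follows by integration by parts. The strip between the heights $1$ and $1+\eps'\theta$ has mean count
\[
(t-t')|\theta|(\eps')^{-1}\bigl(1+O(\tau/T)\bigr),
\]
and fluctuations $\prec1+(\tau|\theta|T)^{1/2}$. This proves \eqref{eq:counts} for fixed parameters. A polynomial grid and the monotonicity of the counts make it uniform. We may also assume that $|B_j(t)-B_j(t')|\le\tau^{9/20}$.

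\textit{Step 3: The barrier.} Given $V$ and $\sigma$, put $\theta_j=b_j(V)+\sigma K^{-3/2}$, so that $|\theta_j|\le T^{1/50}$. For $K<i\le L$, let $v_i(u)=R(u)+V_i/\eps(u)$. For $j\le K$, let $v_j(u')$ be $R(u')+V_j/\eps'$, rounded to an integer in the direction $\sigma$. Let $v_j$ increase by one at each later atom of $\Pi_j$ of height at most $1+\eps'\theta_j$. By \eqref{eq:counts}, throughout the block,
\begin{equation}\label{eq:Pbarrier}
\eps(u)\bigl(v_j(u)-R(u)\bigr)=V_j+B_j(t)-B_j(t')+(t-t')\,b_j(V)+O(\tau K^{-3/2}).
\end{equation}
In particular, the left side stays within $\tau^{2/5}$ of $V_j$. As in Section~\ref{sec:secular}, it follows that
\begin{equation}\label{eq:Pbarrierrate}
e^{-\eps c_L}\prod_{i\le L,\ i\ne j}\Bigl(1+\frac1{v_j-v_i}\Bigr)=1+\eps'b_j(V)+O(\eps K^{-2}).
\end{equation}

We claim that $\sigma(\ell_i-v_i)\le0$ for all $i\le L$ throughout the block. By \eqref{eq:blockhyp}, this holds at time $u'$, and at all times for $i>K$. For $j\le K$, both $\ell_j$ and $v_j$ are integers that increase by unit jumps, and different $\Pi_j$ have no atoms at a common time. A first violation can thus occur only at an atom of some $\Pi_j$, with $\ell_j=v_j$ just before it.

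At that moment, $\ell_i$ and $v_i$ lie on the same side of $\ell_j$ for each $i\ne j$. Replacing every $\ell_i$ by $v_i$ increases the product in \eqref{eq:Prates} if $\sigma=1$, and decreases it if $\sigma=-1$. By \eqref{eq:Pbarrierrate} and the choice of $\theta_j$,
\[
\sigma\bigl(\sqrt u\,p_j-1-\eps'\theta_j\bigr)\le C\eps K^{-2}-\eps'K^{-3/2}<0 .
\]
So if $\sigma=1$, a jump of $\ell_j$ forces a jump of $v_j$. If $\sigma=-1$, a jump of $v_j$ forces a jump of $\ell_j$. No violation occurs, and \eqref{eq:Pbarrier} at $t=t''$ gives \eqref{eq:block}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ASZ} L.~Ambrosio, G.~Savar\'e and L.~Zambotti. Existence and stability for Fokker--Planck equations with log-concave reference measure. \emph{Probab. Theory Related Fields} 145, 2009.
\bibitem{BDJ} J.~Baik, P.~Deift and K.~Johansson. On the distribution of the length of the longest increasing subsequence of random permutations. \emph{J. Amer. Math. Soc.} 12, 1999.
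\bibitem{BCEHK} Z.~Bao, G.~Cipolloni, L.~Erd\H os, J.~Henheik and O.~Kolupaiev. Law of fractional logarithm for random matrices. Preprint, 2025.
\bibitem{BX} Z.~Bao and R.~Xu. Secular dynamics and the LFL for $\beta$ corner process. arXiv:2611.15096.
\bibitem{BS} G.~Barles and P.~Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.} 4, 1991.
\bibitem{BBBK} J.~Baslingker, R.~Basu, S.~Bhattacharjee and M.~Krishnapur. The Paquette--Zeitouni law of fractional logarithms for the GUE minor process and the Plancherel growth process. Preprint, 2024.
\bibitem{BB} R.~Basu and S.~Bhattacharjee. Limit theorems for extrema of Airy processes. Preprint, 2024.
\bibitem{BK} F.~Benaych-Georges and A.~Knowles. Lectures on the local semicircle law for Wigner matrices. arXiv:1601.04055.
\bibitem{BOO} A.~Borodin, A.~Okounkov and G.~Olshanski. Asymptotics of Plancherel measures for symmetric groups. \emph{J. Amer. Math. Soc.} 13, 2000.
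\bibitem{BO} A.~Borodin and G.~Olshanski. Stochastic dynamics related to Plancherel measure on partitions. \emph{Amer. Math. Soc. Transl. Ser. 2} 217, 2006.
\bibitem{BEY} P.~Bourgade, L.~Erd\H os and H.-T.~Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.} 332, 2014.
\bibitem{CL} E.~C\'epa and D.~L\'epingle. Diffusing particles with electrostatic repulsion. \emph{Probab. Theory Related Fields} 107, 1997.
\bibitem{EYY} L.~Erd\H os, H.-T.~Yau and J.~Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229, 2012.
\bibitem{GXZ} V.~Gorin, J.~Xu and L.~Zhang. Airy$_\beta$ line ensemble and its Laplace transform. arXiv:2411.10829.
\bibitem{HKPV} J.~B.~Hough, M.~Krishnapur, Y.~Peres and B.~Vir\'ag. Determinantal processes and independence. \emph{Probab. Surv.} 3, 2006.
\bibitem{HXX} J.~Huang, S.~Xu and Y.~Xu. Dynamical edge universality and the Airy$_\beta$ line ensemble. arXiv:2611.25364.
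\bibitem{HZ} J.~Huang and L.~Zhang. A convergence framework for Airy$_\beta$ line ensemble via pole evolution. Preprint, 2024.
\bibitem{Joh} K.~Johansson. Discrete orthogonal polynomial ensembles and the Plancherel measure. \emph{Ann. of Math.} 153, 2001.
\bibitem{Kalai} G.~Kalai. Laws of iterated logarithm for random matrices and random permutation. MathOverflow, 2013.
\bibitem{KL} C.~Kipnis and C.~Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady. An approximation of partial sums of independent RV's and the sample DF, I and II. \emph{Z. Wahrsch. Verw. Gebiete} 32, 1975, and 34, 1976.
\bibitem{LP} G.~Lambert and E.~Paquette. Strong approximation of Gaussian $\beta$-ensemble characteristic polynomials: the edge regime and the stochastic Airy function. Preprint, 2020.
\bibitem{Landon} B.~Landon. Edge scaling limit of Dyson Brownian motion at equilibrium for general $\beta\ge1$. Preprint, 2020.
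\bibitem{MP} D.~Monrad and W.~Philipp. Nearby variables with nearby conditional laws and a strong approximation theorem for Hilbert space valued martingales. \emph{Probab. Theory Related Fields} 88, 1991.
\bibitem{NV} J.~Najnudel and B.~Vir\'ag. The bead process for beta ensembles. \emph{Probab. Theory Related Fields} 179, 2021.
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 10.
\bibitem{PZ} E.~Paquette and O.~Zeitouni. Extremal eigenvalue correlations in the GUE minor process and a law of fractional logarithm. \emph{Ann. Probab.} 45, 2017.
\bibitem{RRV} J.~Ram\'irez, B.~Rider and B.~Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24, 2011.
\bibitem{Romik} D.~Romik. \emph{The Surprising Mathematics of Longest Increasing Subsequences}. Cambridge University Press, 2015.
\bibitem{Sodin} S.~Sodin. A limit theorem at the spectral edge for corners of time-dependent Wigner matrices. \emph{Int. Math. Res. Not.}, 2015.
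\bibitem{Strassen} V.~Strassen. An invariance principle for the law of the iterated logarithm. \emph{Z. Wahrsch. Verw. Gebiete} 3, 1964.
\bibitem{Zaitsev} A.~Yu.~Zaitsev. On the Gaussian approximation of convolutions under multidimensional analogues of S.~N.~Bernstein's inequality conditions. \emph{Probab. Theory Related Fields} 74, 1987.
\end{thebibliography}
\end{document}
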